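\documentclass[10pt, reqno]{amsart}
\usepackage[a4paper, centering]{geometry}
\usepackage{amssymb}
\usepackage[mathscr]{euscript}
\usepackage[colorlinks=true]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\Bun}{\mathrm{Bun}} \nc{\Div}{\mathrm{Div}^1} \nc{\Gr}{\mathrm{Gr}} \nc{\Sht}{\mathrm{Sht}}
\nc{\Par}{\mathrm{Par}} \nc{\Perf}{\on{Perf}} \nc{\Spd}{\on{Spd}} \nc{\Spec}{\on{Spec}}
\nc{\Hom}{\on{Hom}} \nc{\End}{\on{End}} \nc{\Ext}{\on{Ext}} \nc{\RHom}{R\!\on{Hom}}
\nc{\Mod}{\on{Mod}} \nc{\Rep}{\on{Rep}} \nc{\Ind}{\on{Ind}} \nc{\Res}{\on{Res}}
\nc{\CT}{\on{CT}} \nc{\Gys}{\on{Gys}} \nc{\tr}{\on{tr}} \nc{\ad}{\on{ad}} \nc{\BC}{\mathcal{BC}}
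\nc{\hG}{\widehat G} \nc{\hT}{\widehat T} \nc{\hg}{\widehat{\mathfrak g}} \nc{\htt}{\widehat{\mathfrak t}}
\nc{\LG}{{}^LG} \nc{\bphi}{\overline\varphi} \nc{\Qlb}{\overline{\mathbb Q}_\ell}
\nc{\cA}{\mathcal A} \nc{\cE}{\mathcal E} \nc{\cF}{\mathcal F} \nc{\cH}{\mathcal H}
\nc{\cL}{\mathcal L} \nc{\cO}{\mathcal O} \nc{\cP}{\mathcal P} \nc{\cS}{\mathcal S}
\nc{\sC}{\mathscr C} \nc{\sD}{\mathscr D} \nc{\sfL}{\mathsf L} \nc{\sfB}{\mathsf B}
\nc{\bB}{\mathbb B} \nc{\bZ}{\mathbb Z}
\numberwithin{equation}{section}

\begin{document}

\title{Supercuspidal blocks and Galois deformation rings via shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a semisimple group over a non-archimedean local field of residue characteristic $p$, and let $\ell\neq p$ be a prime with $\ell>\dim G+1$. Let $\bphi$ be an irreducible $L$-parameter modulo $\ell$, with universal deformation ring $R$. We show that the integral representations whose Fargues--Scholze parameter deforms $\bphi$ are the modules over a product of twisted crossed products of $R$. Nothing is assumed on $p$, on the ramification of $G$, or on the depth. Consequently, if $\bphi$ is a Fargues--Scholze parameter, then so is every lift of $\bphi$. Over $\bphi$, the integral categorical conjecture follows from the rational one at a single parameter, and the $\ell$-part of the formal degree conjecture holds. The main tool is a commutation relation between Chern classes and Hecke operators, which makes vector fields on the stack of $L$-parameters act on sheaves on $\Bun_G$.
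\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Fargues and Scholze \cite{FS} attach an $L$-parameter to each irreducible smooth representation of a reductive group over a local field. They conjecture that the whole category of representations, with integral coefficients, is governed by the stack of $L$-parameters. In particular, congruences between representations should match congruences between parameters. The known cases rest on explicit constructions. In depth zero, \cite{Fu26} computes the parameter on inertia from Deligne--Lusztig theory, under two geometric assumptions, and \cite{CF1,CF2} treat the representations constructed by Yu. When $p$ is small or the group is wildly ramified, there is in general no list of supercuspidal representations to start from. In this paper we determine the blocks with supercuspidal parameter from the geometry of shtukas alone.

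Let $E$ be a non-archimedean local field with residue field $\mathbb F_q$ of characteristic $p$. Let $G$ be a connected semisimple group over $E$. Fix a prime $\ell\neq p$ with $\ell>\dim G+1$. Put $k=\overline{\mathbb F}_\ell$ and $O=\bZ_\ell^{\rm un}$.

Let $\bphi:W_E\to\LG(k)$ be a \emph{supercuspidal} parameter, meaning that its image normalizes no proper parabolic subgroup of $\hG$. Let $S\subseteq\hG(k)$ be its centralizer and $R$ its universal deformation ring over $O$. The group $S$ is finite of order prime to $\ell$, we have $R=O[D]$ for a finite abelian $\ell$-group $D$, and $\cP=[\Spec R/S]$ is a connected component of the stack of $L$-parameters (Proposition \ref{P:component}). Let
\[
\sC=\prod_{b\in B(G)\text{ basic}}\Rep_O(G_b(E))_{\cP}
\]
be the category of smooth representations of the inner forms $G_b(E)$ that lie over $\cP$. Its simple objects are the irreducible $k$-representations with Fargues--Scholze parameter $\bphi$.

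\begin{theorem}[See Subsection \ref{S:end}]\label{T:main}
There are a family of subgroups $H_i\subseteq S$, classes $\alpha_i\in H^2(H_i,O^\times)$, and an equivalence
\[
\sC\cong\prod_i\Mod(R\rtimes_{\alpha_i}H_i).
\]
Under this equivalence, the spectral action of a vector bundle on $\cP$, viewed as an $S$-equivariant $R$-module $N$, is $N\otimes_R-$.
\end{theorem}

Here $R\rtimes_{\alpha}H$ is the $\alpha$-twisted group algebra of $D\rtimes H$ over $O$. If $S$ is trivial, the theorem says that every irreducible representation with parameter $\bphi$ is alone in its block, and that the endomorphism ring of its projective cover is $R$. It is thus a local ``$R=\mathbb T$'' theorem. It has the following consequences.

\begin{theorem}[Corollary \ref{C:lift}]
Let $\overline\pi$ be an irreducible $k$-representation of $G(E)$ with parameter $\bphi$. Then $\overline\pi$ lifts to characteristic zero. Moreover, every lift of $\bphi$ to $\overline{\bZ}_\ell$ is the parameter of an irreducible representation of $G(E)$ whose reduction contains $\overline\pi$.
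\end{theorem}

\begin{theorem}[Corollary \ref{C:cat}]
Let $G$ be quasi-split. The categorical conjecture of Fargues--Scholze holds over $\cP$ with coefficients in $O$ if and only if it holds with coefficients in $\Qlb$ at the Teichm\"uller lift of $\bphi$.
\end{theorem}

\begin{theorem}[Corollary \ref{C:degree}]
Let $\pi$ be an irreducible $\Qlb$-representation of $G(E)$ whose parameter $\varphi$ lifts $\bphi$. The formal degree of $\pi$ has the same $\ell$-adic valuation as $\gamma(0,\on{Ad}\circ\varphi,\psi)$, as predicted by Hiraga--Ichino--Ikeda.
\end{theorem}

We also obtain congruences between automorphic forms with prescribed local parameter (Corollary \ref{C:aut}).

For quasi-split $G$, the categorical conjecture predicts that Theorem \ref{T:main} has exactly one index $i$, and that $H_i=S$. We do not prove this. In particular we prove neither surjectivity of the Fargues--Scholze map nor uniqueness of the generic member of a packet. We also do not treat small $\ell$ or reducible $\bphi$.

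\subsection{Vector fields and Hecke operators}

A character of $D$ is a discrete datum, so no deformation in characteristic zero leads from one lift of $\bphi$ to another. However, a homomorphism $\theta:D\to O/\ell^n$ defines a vector field $u\mapsto\theta(u)u$ on $\Spec R/\ell^n$. We show that these vector fields lift to derivations of Hecke algebras.

A Chern class on the Hecke stack gives an operator $\sfL:T_V\to T_V(1)[2]$. It commutes with a second Hecke operator $T_W$ as long as the two legs are distinct. We compute the failure on the diagonal: the commutator is the class of the diagonal times a Casimir operator (Theorem \ref{T:comm}). This relation holds on all of $\Bun_G$. Pairing it with $\theta$ and integrating over the first leg produces the derivations (Proposition \ref{P:der}).

\subsection{From derivations to blocks}

An algebra over $O[D]$ that carries such derivations is free over $O[D]$, by a Bockstein argument. This already gives all lifts of $\bphi$. To see that the block is no larger, we use $\sfL$ again. The traces of its powers detect the cohomology of all finite $\ell$-subgroups of $G_b(E)$. On the other hand, $\sfL$ is $W_E$-equivariant, so it has only $r=\dim H^0(W_E,\hg(1))$ components. This bounds the growth of $\Ext$ groups, and the ring $R$ accounts for all of that growth.

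Both steps need the Hecke operators to be exact on $\sC$. We deduce this from an Artin vanishing theorem for shtuka spaces. Some care is required, because non-minuscule Schubert cells are not rigid spaces in mixed characteristic.

\subsection{Organization of the paper}

Section \ref{S:basic} recalls the spectral action and describes $\cP$. Section \ref{S:exact} proves exactness. Section \ref{S:comm} proves the commutation relation, and is independent of Section \ref{S:exact} until its last subsection. Section \ref{S:blocks} proves Theorem \ref{T:main}, and Section \ref{S:app} contains the applications.

\subsection{Related work}

For $\mathrm{GL}_n$, the comparison of deformations of supercuspidal representations and of their parameters is due to Dat \cite{Dat12}, and the integral categorical conjecture at such parameters is covered by Zou \cite{Zou}. Depth-zero regular supercuspidal blocks are studied in \cite{Fu25}, using Deligne--Lusztig theory. Zhu \cite{Zhu} proves a tame categorical correspondence in a different geometric setting. Dat and Fintzen \cite{DF} reduce the integral blocks of tame groups to depth zero. Cotner and Feng \cite{CF1,CF2} compare the Fargues--Scholze parameters of Yu's representations with Kaletha's. Theorem \ref{T:main} uses none of these results. Its form is that of the nilpotent blocks of Brou\'e and Puig \cite{BP}.

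Several ideas come from elsewhere. The operator $\sfL$ is the one used by Ginzburg \cite{Gin} in the geometric Satake equivalence. The commutation relation is a first-order analogue of the action of Hochschild cochains in geometric Langlands studied by Beraldo \cite{Ber}. Commutators supported on the diagonal also appear over function fields in the work of Liu and Wang \cite{LW}. Detecting group cohomology by Chern classes goes back to Venkov and Quillen. Hansen \cite{Han} observed that a Stein property of shtuka spaces would give exactness at supercuspidal parameters; see \cite{Yang} for a recent case of that property. Our use of nearby cycles in Section \ref{S:exact} follows an idea of Caraiani and Scholze \cite{CS}.

\subsection{Notation}

We write $\LG=\hG\rtimes\on{Gal}(E_G/E)$, where $E_G$ is the splitting field of the quasi-split form. We put $\hg=\on{Lie}\hG$ and fix $\sqrt q\in O$. For a maximal torus $T$ of $G$ and $\lambda,\mu\in X_*(T)$, put
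\[
(\lambda,\mu)=\sum_\alpha\langle\alpha,\lambda\rangle\langle\alpha,\mu\rangle,
\]
where $\alpha$ runs over the roots. The bound on $\ell$ implies that this form and the Killing form of $\hg$ are nondegenerate modulo $\ell$. It also implies that $\ell$ is not a torsion prime, and is prime to $[E_G:E]$ and to the orders of the centers of $G$ and $\hG$. All pushforwards are derived, and ULA means universally locally acyclic.

\section{Basic notions}\label{S:basic}

\subsection{Hecke operators and the spectral action}\label{S:facts}

Let $\Lambda$ be $O$ or $O/\ell^n$. We write $\sD(\Bun_G,\Lambda)$ for the category of lisse sheaves, and $\Par$ for the stack of $L$-parameters. We use the following results.

\begin{enumerate}
\item A representation $V$ of $(\LG)^I$ has a Satake sheaf $\cS_V$, which is perverse and ULA over $(\Div)^I$. It defines a Hecke operator $T_V:\sD(\Bun_G)\to\sD(\Bun_G\times(\Div)^I)$, with values in the full subcategory of $W_E^I$-equivariant objects. At a geometric point of $(\Div)^I$, the functor $T_V$ preserves compact objects, and $T_{V^\vee}$ is left and right adjoint to it \cite[Chapter VI, IX.2]{FS}.
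\item There is an action $N\mapsto N*-$ of $\Perf(\Par)$ on $\sD(\Bun_G)$. The vector bundle attached to $V$, with its $W_E^I$-action, acts by $T_V$, compatibly with fusion \cite[Theorem X.0.1]{FS}.
\item The parameter of a representation of $G_b(E)$ with $b$ non-basic is not supercuspidal \cite[Theorem IX.7.2]{FS}.
\item For $K\subseteq G_b(E)$ open and pro-$p$, the Hecke algebra of $K$ is finite over the spectral Bernstein center \cite{DHKM2}.
\end{enumerate}

\subsection{The component of a supercuspidal parameter}

Choose $\tau$ in a pro-$\ell$ Sylow subgroup of $I_E$ that generates $\bZ_\ell(1)$, and an arithmetic Frobenius $\on{Fr}\in W_E$.

\begin{proposition}\label{P:component}
\begin{enumerate}
\item The groups $\bphi(W_E)$ and $S$ are finite of order prime to $\ell$. Thus $\bphi$ has a \emph{Teichm\"uller lift} $\varphi_0:W_E\to\LG(O)$ with the same finite image.
\item The connected centralizer of $\varphi_0(I_E)$ is a torus $\hT_1$. Let $F$ be the automorphism of $\hT_1$ induced by $\varphi_0(\on{Fr})$. Then $F-1$ is invertible on $\on{Lie}\hT_1$.
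\item Let $D$ be the $\ell$-primary quotient of $X^*(\hT_1)/(F-q)$, and let $u_\lambda\in D$ be the image of $\lambda$. Then $R=O[D]$. In the universal deformation, $\tau$ acts on the $\lambda$-weight space of any representation by $u_\lambda$.
\item The stack $\cP=[\Spec R/S]$ is a connected component of $\Par$. The rank $r$ of $D$ equals $\dim_kH^0(W_E,\hg(1))$.
\end{enumerate}
\end{proposition}

\begin{proof}
The group $\bphi(W_E)$ is finite and solvable. By Borel--Tits \cite{BT}, it normalizes no nontrivial unipotent subgroup of $\hG$. So it has no nontrivial normal $\ell$-subgroup. The same holds for its image in $\mathrm{GL}(\hg)$, since the kernel is contained in the center of $\hG$. By Hall--Higman \cite[Theorem B]{HH}, an element of order $\ell$ in that image would have a minimal polynomial of degree at least $\ell-1>\dim\hg$. Hence $\bphi(W_E)$ has order prime to $\ell$, and $\varphi_0$ exists.

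The centralizers of $\varphi_0(I_E)$ and $\varphi_0(W_E)$ are therefore smooth, with reductive identity components \cite[Appendix A]{DHKM1}. The group $S$ contains no nontrivial torus, since $\bphi$ is supercuspidal. It contains no element of order $\ell$, by Borel--Tits. This proves (1).

A connected reductive group that has a semisimple automorphism with finitely many fixed points is a torus \cite[10.12]{St68}. Since $\on{Lie}S=0$, we get (2).

Let $I^\ell$ be the kernel of $I_E\to\bZ_\ell(1)$. After conjugation, a deformation of $\bphi$ agrees with $\varphi_0$ on $I^\ell$. It is then $c\cdot\varphi_0$, for a cocycle $c$ of $W_E/I^\ell$ with values in the formal completion of $\hT_1$. By (2), there is a unique conjugate with $c(\on{Fr})=1$. The remaining condition is $F(c(\tau))=c(\tau)^q$. This proves (3).

The orbit of $\bphi$ is closed and its stabilizer is linearly reductive. By Luna's slice theorem \cite{AHR}, the stack $\Par$ is $[\Spec R/S]$ over the henselization of its coarse space at $\bphi$. This henselization is finite over $O$, so it is a connected component. Finally, $r$ is the multiplicity of the eigenvalue $q$ of $F$ on $\on{Lie}\hT_1\otimes k$. It equals the multiplicity of $q^{-1}$, because $F$ is an automorphism of finite order of a lattice.
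\end{proof}

\subsection{The category $\sC$}

By \ref{S:facts}(3), sheaves lying over $\cP$ vanish on all non-basic strata. So the summand $\sD(\Bun_G,O)_\cP$ is the derived category of $\sC$.

\begin{lemma}\label{L:sym}
Each block of $\sC$ is the module category of a direct factor of the Hecke algebra of an open pro-$p$ subgroup. This factor is finite free over $O$, and $f\mapsto f(1)$ is a symmetrizing form on it. In particular, finitely generated projective objects of $\sC$ become injective modulo $\ell$.
\end{lemma}

\begin{proof}
A block has a single depth \cite[Appendix A]{Dat09}, which gives the first assertion. Finiteness follows from \ref{S:facts}(4), because $R$ is finite over $O$. The pairing $(f,g)\mapsto(f*g)(1)$ on the Hecke algebra is nondegenerate modulo $\ell$, as one sees on double cosets. Hence it is perfect on a direct factor of finite rank.
\end{proof}

\section{Exactness of Hecke operators}\label{S:exact}

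In this section the coefficient field is $k$. Fix a complete algebraically closed extension $C$ of $E$ with value group $\mathbb R_{>0}$. The letter $C'$ denotes a variable complete algebraically closed extension of $C$. An \emph{affinoid} is an affinoid perfectoid space over the tilt of some $C'$.

\subsection{Charts}

A \emph{pro-$p$ cover} is a cofiltered limit of finite \'etale surjections of $p$-power degree. Normalized traces show that pullback along a pro-$p$ cover is split injective on cohomology, with or without supports.

\begin{definition}
Let $Y$ be a locally spatial diamond over $\Spd C$. A \emph{chart} of $Y$ is an affinoid $U=\varprojlim U_\beta$ that is a pro-$p$ cover of a spatial diamond $U_0$, separated and \'etale over some $Y_{C'}$.

A bounded complex $\cF$ on an affinoid $U$ is \emph{connective} if $H^i(U',\cF)=0$ for all $i>0$ and all affinoids $U'$ \'etale over some $U_{C'}$.
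\end{definition}

An affinoid \'etale over a chart is a chart \cite[Proposition 11.23]{Sch17}. If $\cF$ is connective, the vanishing extends to affinoid pro-\'etale $U'$ by continuity \cite[Proposition 14.9]{Sch17}.

\begin{lemma}\label{L:boundary}
Let $U$ be an affinoid, $\cF$ a bounded overconvergent complex on $U$, and $f\in\cO^+(U)$. Let $j:U^\circ\to U$ be the inclusion of $\{|f|=1\}$. If $\cF$ is connective on $U^\circ$, then $H^i(U,j_!j^*\cF)=0$ for $i>0$.
\end{lemma}

\begin{proof}
We may assume that $U$ is defined over $C$. Embed $U$ as a Zariski closed subspace of the polydisc with coordinates indexed by $\cO^+(U)$. For a finite set $J$ of coordinates containing $f$, let $g_J:U\to\bB^J$ be the projection. Then
\[
R\Gamma(U,j_!j^*\cF)=\varinjlim_JR\Gamma(\bB^J,j_!j^*g_{J*}\cF),
\]
where on the right $j$ is the inclusion of $\{|x_f|=1\}$. Let $\Psi$ be the nearby cycle functor from $\bB^J$ to its special fiber $\mathbb A^J$. It commutes with $j_!$ by \cite[Corollary 3.5.11]{Hub}. By Artin's affine Lefschetz theorem \cite[XIV, 3.1]{SGA4}, it suffices to prove the following: if $s\in\mathbb A^J$ is a point of dimension $e$ with $x_f(s)\neq0$, then the stalk of $\Psi g_{J*}\cF$ at $s$ lies in degrees $\le-e$.

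This stalk is $R\Gamma(Z,\cF)$, where $Z$ is the affinoid pro-\'etale over $U^\circ$ defined by the strict henselization at $s$. Choose coordinates $x_1,\dots,x_e$ that are algebraically independent at $s$. Let $\eta$ be the perfected maximal unramified cover of the Gauss point of $\bB^e$. Then $Z$ maps to $\eta$. The Galois group of $\eta$ is pro-$p$, because its residue field is separably closed and its value group is divisible.

Let $C'$ be a completed algebraic closure of the field of $\eta$, and let $t_i\in C'$ be the value of $x_i$. Consider the torus $\Theta=\{|x_i-t_i|=1/2\}\subseteq\bB^e_{C'}$. It maps to the Gauss point of $\bB^e$. By Hensel's lemma this map lifts to $a:\Theta\to\eta$, and $Z\times_\eta\Theta$ is affinoid pro-\'etale over $U^\circ_{C'}$.

Sheaves on $\eta$ form a semisimple category, and $H^e(\Theta,k)\neq0$. So $k[-e]$ is a direct summand of $a_*k$. By base change \cite[Proposition 17.6]{Sch17} and overconvergence, $\cF[-e]$ is a direct summand of the pushforward of $\cF$ from $Z\times_\eta\Theta$ to $Z$. Hence $H^i(Z,\cF)$ embeds in $H^{i+e}(Z\times_\eta\Theta,\cF)$, which vanishes for $i>-e$.
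\end{proof}

\begin{lemma}\label{L:Runge}
Let $\cF$ be a bounded ULA complex on $Y$, let $U$ be a chart of $Y$, and let $f\in\cO(U)$. Put $U(s)=\{|f|\le s\}$. If $\cF$ is connective on $\{|f|\ge1\}$, then $H^i(U,\cF)\to H^i(U(1),\cF)$ is injective for $i>0$.
\end{lemma}

\begin{proof}
We show that the relative cohomology $H^i(U,U(1);\cF)$ vanishes for $i>0$. Suppose it contains a nonzero class $\gamma$. Let $s$ be the infimum of those $t\geq 1$ for which $\gamma$ is nonzero on $(U(t),U(1))$. By continuity and overconvergence, $\gamma$ is nonzero on $U(s)$, so $s>1$. By Lemma \ref{L:boundary} applied to $U(s)$, it is nonzero on the closed subset $\{|f|<s\}$. We will show that it is nonzero on $U(t)$ for some $t<s$, which is a contradiction.

Let $\bB(t)$ be the closed disc of radius $t$, with coordinate $z$. The quasicompact open subset
\[
N=\{|f-z|\le1/2\}\subseteq U\times\bB(s)
\]
descends to $N_\beta\subseteq U_\beta\times\bB(s)$ for large $\beta$. We take $\beta$ so large that $\gamma$ also descends. The space $N$ is a disc bundle over $U(s)$. The preimages in $N$ of $Z=\{|z|<s\}$ and of $\bB(t)$, for $1\le t<s$, are the preimages of $\{|f|<s\}$ and of $U(t)$.

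Let $a:N_\beta\to\bB(s)$ be the projection. The Verdier dual $\mathbb D\cF$ is ULA, so $\mathcal K=a_!\mathbb D\cF$ is perfect-constructible. Moreover $R\Gamma(N_\beta,\cF\otimes a^*\mathcal G)=\RHom(\mathcal K,\mathcal G)$ for every $\mathcal G$ \cite[IV.2.1, IV.2.19, IV.2.25]{FS}. So at level $\beta$, restriction from $\{|f|<s\}$ to $U(t)$ is the map
\[
\RHom(\mathcal K,k_Z)\longrightarrow\RHom(\mathcal K|_{\bB(t)},k).
\]
This is an isomorphism for $t$ close to $s$. Indeed, by d\'evissage we may take $\mathcal K=v_!k$ with $v$ quasicompact, separated and \'etale. The claim is then that $v^{-1}(Z)$ and $v^{-1}(\bB(t))$ have the same cohomology. This holds because, by semistable reduction, the preimage of $\{t\le|z|<s\}$ is a disjoint union of annuli for $t$ close to $s$.

Thus $\gamma$ is nonzero on $U(t)$ at level $\beta$. It stays nonzero on the pro-$p$ cover.
\end{proof}

\begin{lemma}\label{L:local}
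Let $\cF$ be a bounded ULA complex on $Y$. Connectivity of $\cF$ on a chart is local for the analytic topology, and it can be checked on a pro-$p$ cover.
\end{lemma}

\begin{proof}
The second assertion follows from injectivity of pullback. For the first, Tate's reduction \cite[Proposition 2.4.20]{KL} leaves the case of a cover by $\{|f|\le1\}$ and $\{|f|\ge1\}$. Apply Lemma \ref{L:Runge} to each affinoid \'etale over the chart.
\end{proof}

\subsection{Artin vanishing for shtuka spaces}

On the Fargues--Fontaine curve there are exact sequences
\[
0\to\cO^{n-1}\to\cO(1)^n\to\cO(n)\to0,\qquad 0\to\cO\to\cO(n)\to\cO/t^n\to0.
\]
The Banach--Colmez space $\BC(\cO(1))$ is a perfectoid open disc, and its closed subdiscs are subgroups. Hence $\BC(\cO(n))$ and $B_{\rm dR}^+/t^n$ are increasing unions of quasicompact open subgroups, each of which has a pro-$p$ cover by a closed perfectoid polydisc of dimension $n$.

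\begin{proposition}\label{P:conn}
Let $Y$ be a finite closed union of Schubert cells in $\Gr_{G,C}$, and let $\cF$ be a perverse Satake sheaf supported on $Y$. Then $\cF$ is connective on every chart of $Y$.
\end{proposition}

\begin{proof}
First consider a single cell $\Gr_\nu$, of dimension $d_\nu$, and the sheaf $k[d_\nu]$. The cell is covered by translates of a product of spaces $B_{\rm dR}^+/t^n$. So it is covered by open subsets $Y_0$ with a pro-$p$ cover $\bB\to Y_0$ by a polydisc of dimension $d_\nu$.

An affinoid \'etale over $\bB$ is the perfection of a smooth rigid affinoid. So $k[d_\nu]$ is connective on $\bB$, by Artin vanishing for such affinoids \cite[Corollary 6.2]{Berk}. A chart $U$ of $\Gr_\nu$ maps locally into some $Y_0$, and $U\times_{Y_0}\bB$ is locally affinoid pro-\'etale over $\bB$. By Lemma \ref{L:local}, $k[d_\nu]$ is connective on $U$.

Now let $U$ be a chart of $Y$. We show by descending induction on $d_\nu$ that $\cF$ is connective near each point of $U$ above $\Gr_\nu$. This suffices by Lemma \ref{L:local}. Shrink $U$ so that it meets only $\Gr_\nu$ and cells of larger dimension. The preimage $Z$ of $\Gr_\nu$ is then defined by bounds on orders of poles. It is therefore Zariski closed in $U$ \cite[Proposition II.0.2]{FS}.

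By induction and Lemma \ref{L:local}, $\cF$ is connective on every affinoid \'etale over $U\setminus Z$. Let $U'$ be an affinoid \'etale over $U_{C'}$. Apply Lemma \ref{L:Runge} successively to the functions in the ideal of $Z$, and pass to the limit. This gives an injection
\[
H^i(U',\cF)\hookrightarrow H^i(U'\times_UZ,\cF)\qquad(i>0).
\]
The affinoid $U'\times_UZ$ is a chart of $\Gr_\nu$. On it, $\cF$ has constant cohomology sheaves in degrees $\le-d_\nu$. So the right side vanishes by the first case.
\end{proof}

\begin{proposition}\label{P:Artin}
Let $b,b'$ be basic and let $K\subseteq G_b(E)$ be open and pro-$p$. For every representation $V$ of $\hG_k$, the stalk at $b'$ of $T_V(\on{cInd}_K^{G_b(E)}k)$ lies in degrees $\ge0$.
\end{proposition}

\begin{proof}
Fix an embedding $G\subseteq\mathrm{SL}_N$, and let $x$ be the point of the curve given by $C$. Let $Y\subseteq\Gr_{G,C}$ be the locus where the matrix has poles of order at most $m$. We take $m$ so large that $Y$ supports $\cS_V$. Let $\Sht$ be the space of modifications between $\cE_b$ and $\cE_{b'}$ at $x$ with this bound. It is a $G_b(E)$-torsor over an open subset of $Y$. The stalk in question is $R\Gamma_c(\Sht/K,\cS_V)$, which is a summand of $R\Gamma_c(\Sht,\cS_V)$.

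Since $G$ is semisimple and $b,b'$ are basic, the associated vector bundles of rank $N$ are trivial. So $\Sht$ is a subfunctor of $\BC(\cO(m))^{N^2}$. It is defined by asking that, at each classical point $y\neq x$ of the curve, the matrix lie in the closed subvariety of isomorphisms of $G$-torsors. On an affinoid, each of these conditions is Zariski closed in the untilt at $y$, hence Zariski closed \cite[Proposition II.0.2]{FS}.

It follows that $\Sht$ is an increasing union of quasicompact open subsets, each with an affinoid pro-$p$ cover $U$. Such a $U$ is a chart of $Y$. By Proposition \ref{P:conn}, $H^i(U_\beta,\mathbb D\cS_V)=0$ for $i>0$ at every finite level $\beta$. By duality, $H^i_c(U_\beta,\cS_V)=0$ for $i<0$. Pass to the colimit over $\beta$, descend along the pro-$p$ cover, and pass to the union.
\end{proof}

\begin{corollary}\label{C:exact}
Every vector bundle on $\cP$ acts on $\sC$ by an exact functor that preserves finitely generated projective objects.
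\end{corollary}

\begin{proof}
Every vector bundle on $\cP$ is a sum of summands of bundles coming from representations $V$ of $\hG$. Let $P,P'\in\sC$ be finitely generated projective, with reductions $\overline P,\overline P'$. The complex $T_V\overline P$ is a bounded complex of projectives, with cohomology in degrees $\geq 0$ by Proposition \ref{P:Artin}. Projectives are injective by Lemma \ref{L:sym}, so we may take its terms in degrees $\ge0$. The same holds for $T_{V^\vee}\overline P'$. Hence
\[
\Hom(\overline P',T_V\overline P[i])=\Hom(T_{V^\vee}\overline P',\overline P[i])=0\qquad(i>0).
\]
So $T_V\overline P$ is concentrated in degree $0$, and it is projective. By Nakayama's lemma $T_VP$ is projective. Thus $T_V$ is right $t$-exact. It is left $t$-exact because its left adjoint $T_{V^\vee}$ is right $t$-exact.
\end{proof}

\section{Chern classes and Hecke operators}\label{S:comm}

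In this section $\Lambda=O/\ell^n$.

\subsection{The class $\sfL$}

The map $\Div\to*$ is proper and cohomologically smooth, with dualizing complex $\Lambda(1)[2]$. We write $\int$ for its trace map. Let $x:Y\to\Div$ have graph $\Gamma_x$. Purity gives
\[
H^4_{\Gamma_x}(Y\times\Div,\Lambda(2))=H^2(Y,\Lambda(1)),
\]
and $\int$ is left inverse to the Gysin map.

A family $\cE$ of $G$-bundles over $Y$ restricts to a $G$-torsor on each divisor. Let $c(\cE)\in H^4(Y\times\Div,\Lambda(2))$ be the second Chern character of the adjoint bundle of this torsor. A modification $\cE\dashrightarrow\cE'$ at $x$ identifies the two torsors away from $\Gamma_x$. So $c(\cE')-c(\cE)$ has a canonical lift to cohomology with supports in $\Gamma_x$. This lift is a class
\[
\sfL(\cE,\cE')\in H^2(Y,\Lambda(1)).
\]
It has the following properties.
\begin{itemize}
\item[(L1)] It is additive under composition of modifications at $x$.
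\item[(L2)] It depends only on the modification in an \'etale neighborhood of $\Gamma_x$.
\item[(L3)] Suppose that $G$ is split, and that the modification comes from a Borel subgroup, with induced $T$-bundles $\cL$ and $\cL(\lambda x)$. Then
\[
\sfL=\sum_\alpha\langle\alpha,\lambda\rangle\,c_1(\cL_\alpha|_x)+\tfrac12(\lambda,\lambda)\,c_1(\cO(x)|_x).
\]
\end{itemize}
The first two hold by construction and excision. For (L3), use $c(\cE)=\frac12\sum_\alpha c_1(\cL_\alpha)^2$ and $\sfL=\int(c(\cE')-c(\cE))$. Conventions may replace $\lambda$ by $-\lambda$ throughout, which will not matter.

Multiplication by $\sfL$ on the global Hecke stack gives natural transformations $\sfL:T_V\to T_V(1)[2]$. They commute with morphisms in $V$.

\subsection{Two legs}

From now on $V=\hg$, and $W$ is a representation of $\LG$ that is tilting for $\hG$. Let $\cH$ be the global Hecke stack with two legs $x,y$. The sheaf $\cS_{V\boxtimes W}$ on $\cH$ is a pushforward from each of the two convolution stacks, which perform the modifications in the two possible orders. The class $\sfL$ of the modification at $x$ therefore gives two morphisms
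\[
\sfL',\sfL'':\cS_{V\boxtimes W}\to\cS_{V\boxtimes W}(1)[2].
\]
For $\sfL'$ the modification at $x$ comes first, and for $\sfL''$ it comes second. On an object $\cF$ they induce $T_W(\sfL_\cF)$ and $\sfL_{T_W\cF}$. By (L2), they agree away from the diagonal $\Delta\subseteq(\Div)^2$.

Suppose for a moment that $G$ is split, and let $A\subseteq T(E)$ be a finite subgroup. Restrict $\cH$ to the trivial bundle with its $A$-action. Let $\CT$ be the sum of the compactly supported cohomologies of the semi-infinite orbits, with the usual shifts. By \cite[VI.7, VI.9, VI.11]{FS}, $\CT(\cS_{V\boxtimes W})$ is the constant sheaf $V\otimes W=\bigoplus V_\lambda\otimes W_\mu$ on $BA\times(\Div)^2$.

\begin{lemma}\label{L:split}
\begin{enumerate}
\item At every geometric point of $(\Div)^2$, the operator $\CT(\sfL')$ is diagonal. It acts on $V_\lambda\otimes W_\mu$ by the class in $H^2(A,\Lambda(1))$ of the character $(\lambda,-)$ of $T$.
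\item Let $A=1$. The diagonal block of $\CT(\sfL'')-\CT(\sfL')$ on $V_\lambda\otimes W_\mu$ is the scalar $(\lambda,\mu)[\Delta]\in H^2((\Div)^2,\Lambda(1))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The operator is a matrix with entries in $H^2(BA\times(\Div)^2,\Lambda(1))$. Since $(\Div)^2$ is connected, its value at a geometric point does not depend on the point. Away from $\Delta$, the Grassmannian is a product and the class comes from the first factor. There the claim is (L3).

(2) In either convolution stack, the preimage of a semi-infinite orbit is stratified by the types $(\lambda,\mu)$ of the two steps. This filters $V\otimes W$ by local subsystems, with graded pieces $V_\lambda\otimes W_\mu$. The subsystems are sums of such blocks, as one checks away from $\Delta$. Multiplication by a cohomology class preserves the filtration. So each diagonal block is multiplication by the restriction of the class to the corresponding stratum.

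On that stratum (L3) applies, with $\cL$ trivial for $\sfL'$ and with $\cL=\cO(\mu y)$ for $\sfL''$. The difference is $\sum_\alpha\langle\alpha,\lambda\rangle\langle\alpha,\mu\rangle[\Delta]$.
\end{proof}

To pass to general $G$, we use the following comparison. Let $b$ be basic and let $A\subseteq G_b(E)$ be an elementary abelian $\ell$-group. Since $\ell$ is not a torsion prime, $A$ lies in a maximal torus \cite{St75}. Choose a finite Galois extension $E'/E$ that splits this torus and over which $A$ is defined.

Let $\Sigma=\Spd\breve E'$, which is \'etale over $\Div$. The bundle $\cE_b$ is trivial on the corresponding cover of the curve. Remove from $\Sigma^2$ the graphs of the nontrivial deck transformations, and call the result $\mathcal U$. By (L2):
\begin{itemize}
\item[$(*)$] Over $\mathcal U$, the fiber of $\cH$ at $\cE_b$, with its Satake sheaves, its $A$-action and the operators $\sfL',\sfL''$, agrees with the corresponding data for the split group $G_{E'}$ over $E'$ at the trivial bundle.
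\end{itemize}

For a complex $\mathcal K$ on a stack over $(\Div)^2$ and an endomorphism $\Omega$ of $\mathcal K|_\Delta$, define
\[
\Gys(\Omega):\ \mathcal K\to\mathcal K\otimes\Lambda_\Delta\xrightarrow{\ \Omega\ }\mathcal K\otimes\Lambda_\Delta\to\mathcal K(1)[2].
\]
The last arrow is the Gysin map of $\Delta$. Note that $\Gys(\Omega)$ vanishes at every geometric point of $(\Div)^2$.

\begin{theorem}\label{T:comm}
On each connected component of $\Bun_G$ there is an $\LG$-equivariant endomorphism $\Omega$ of $V\otimes W$ such that
\begin{equation}\label{E:comm}
\sfL_{T_W\cF}-T_W(\sfL_\cF)=\Gys(\Omega)
\end{equation}
for all $\cF$. Moreover, there is an $\LG$-equivariant automorphism $\kappa$ of $\hg$, independent of the component and of $W$, such that for all $h\in\hg$ the endomorphism $\tr_V((\ad h\otimes1)\Omega)$ of $W$ is the action of $\kappa(h)$.
\end{theorem}

\begin{proof}
Write $\cS=\cS_{V\boxtimes W}$, and let $i$ be the inclusion of $\cH|_\Delta$. Since $\cS$ is ULA, we have $i^!\cS=i^*\cS(-1)[-2]$. The morphism $\sfL''-\sfL'$ vanishes away from $\Delta$. So it equals $\Gys(\Omega)$ for an endomorphism $\Omega$ of $i^*\cS=\cS_{V\otimes W}$. By geometric Satake, $\Omega$ is a locally constant function on $\Bun_G$ with values in $\End_{\LG}(V\otimes W)$. This gives \eqref{E:comm}.

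Suppose that $G$ is split, and consider the component of the trivial bundle. Applying $\CT$ to $\Gys(\Omega)$ gives $[\Delta]\cdot\Omega$. We have $\int_x[\Delta]=1$. So by Lemma \ref{L:split}(2), the diagonal block of $\Omega$ on $V_\lambda\otimes W_\mu$ is $(\lambda,\mu)$.

Let $h\in\htt=X^*(T)\otimes\Lambda$. Then $\tr_V((\ad h\otimes1)\Omega)$ commutes with $\hT$, and only diagonal blocks contribute to it. It acts on $W_\mu$ by $\sum_\lambda\langle h,\lambda\rangle(\lambda,\mu)$, where $\lambda$ runs over the coroots. This is the action of
\[
\kappa(h)=\sum_\lambda\langle h,\lambda\rangle(\lambda,-)\in\htt.
\]
The map $\kappa$ is the composite of the two Killing forms. It is a unit scalar on each simple factor, so it extends to $\hg$. The two maps $\hg\to\End(W)$ that we are comparing are $\hG$-equivariant and agree on $\htt$. Hence they are equal.

In general, evaluate $\Omega$ at the basic point $\cE_b$ of the component. Let $\Omega'$ be the element just computed for $G_{E'}$. By $(*)$, $\Gys(\Omega-\Omega')=0$ over $\mathcal U$. So $\Omega-\Omega'$ is the residue of a class in $\Ext^1(\cS,\cS)$ over $\mathcal U\setminus\Delta$.

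There the Grassmannian is a product, and the relative $\Hom$ sheaf is $\End_{\hG}(V)\otimes\End_{\hG}(W)$. The relative $\Ext^1$ sheaf vanishes. Indeed, since $H^2(BG,\Lambda)=0$, it can be computed equivariantly, hence in $\Rep(\hG\times\hG)$, and $V\boxtimes W$ is tilting. So the residue lies in $\End_{\hG}(V)\otimes\End_{\hG}(W)$. Such an element does not contribute to the partial trace, because $\hg$ has no invariant linear form.
\end{proof}

\subsection{Traces of powers of $\sfL$}

Take $\Lambda=k$, fix a geometric point of $\Div$, and trivialize Tate twists. The Killing form gives maps $\on{coev}:1\to V\otimes V$ and $\on{ev}:V\otimes V\to1$. The composite
\[
\zeta_j=\on{ev}\circ(\sfL^j\otimes1)\circ\on{coev}
\]
is a degree $2j$ endomorphism of the unit Hecke kernel. So it is a class in $H^{2j}(\Bun_G,k)$. Put $m=\dim G$.

\begin{lemma}\label{L:zeta}
Let $b$ be basic and let $A\subseteq G_b(E)$ be an elementary abelian $\ell$-group. Then $H^*(A,k)$ is finite over $k[\zeta_1,\dots,\zeta_m]$.
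\end{lemma}

\begin{proof}
By $(*)$ we may assume that $G$ is split and $A\subseteq T(E)$. The functor $\CT$ is symmetric monoidal on the Satake category. So Lemma \ref{L:split}(1) with $W=V$ gives $\zeta_j|_A=\sum_\lambda(\lambda,-)^j$, where $\lambda$ runs over the coroots.

View these classes as polynomials on $A\otimes k\subseteq X_*(T)\otimes k$, and let $a$ be a common zero. Since $\ell>m$, Newton's identities give $(\lambda,a)=0$ for all coroots $\lambda$. Hence $a=0$.
\end{proof}

\subsection{Vector fields}

Let $\pi:\Spec R\to\cP$ be the projection and put $\cA=\pi_*\cO$. Let $\theta:D\to\Lambda$ be a homomorphism. It is an element of $\on{Lie}\hT_1\otimes\Lambda$ on which $F$ acts by $q$. So it defines a cocycle
\[
\theta:W_E\to\hg\otimes R/\ell^n=\Gamma(\cP_\Lambda,\cA\otimes\hg),
\]
whose value at $\tau$ acts on a weight space of weight $\lambda$ by $\theta(u_\lambda)$. For each $W$, this cocycle defines an extension of $W_E$-equivariant vector bundles, with class $\theta_W:W\to\cA\otimes W[1]$.

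\begin{proposition}\label{P:xi}
There is a natural transformation $\xi:\mathrm{id}\to(\cA*-)[1]$ of exact functors on $\sD(\Bun_G,\Lambda)_\cP$ such that
\[
\xi_{T_W\cF}-T_W(\xi_\cF)=\theta_W*\cF
\]
as morphisms $T_W\cF\to\cA*T_W\cF[1]$ of $W_E$-equivariant objects.
\end{proposition}

\begin{proof}
Put $\theta'=\kappa^{-1}\theta$. Compose $\sfL:T_V\to T_V(1)[2]$ with $\theta'_V$ and take the partial trace over $V$. This gives a morphism $\cF\to\cA*\cF(1)[3]$ over $\Bun_G\times\Div$. Define $\xi_\cF$ to be its integral over $\Div$.

Apply the same three operations, in the leg $x$, to \eqref{E:comm}. They commute with $T_W$ in the leg $y$. For the first two, this is because the spectral action is monoidal and compatible with fusion. So the left side becomes $\xi_{T_W\cF}-T_W(\xi_\cF)$.

The first two operations also commute with the maps $\Lambda\to\Lambda_\Delta\to\Lambda(1)[2]$. So they turn the right side into $\Gys(\tr_V(\theta'_V\Omega))$, which is $\Gys(\theta_W)$ by Theorem \ref{T:comm}. Since $\int_x$ is left inverse to the Gysin map of $\Delta$, its integral is $\theta_W$, up to a sign that we absorb into $\xi$.
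\end{proof}

\section{The structure of supercuspidal blocks}\label{S:blocks}

\subsection{De-equivariantization}

By Corollary \ref{C:exact}, $\cA*-$ is an exact monad on $\sC$. Let $\sC^\sharp$ be its category of modules. It is an $R$-linear abelian category with a semilinear action of $S$. By Galois descent along $\pi$, $\sC$ is the category of $S$-equivariant objects of $\sC^\sharp$.

Let $\Res:\sC^\sharp\to\sC$ be the forgetful functor. Its left adjoint $\Ind$ is also its right adjoint, and $\Ind\Res P=\bigoplus_{s\in S}s^*P$. For a vector bundle $N$ on $\cP$ we have
\begin{equation}\label{E:proj}
N*\Res P=\Res(\pi^*N\otimes_RP).
\end{equation}

Both $\Ind$ and $\Res$ preserve projectivity and injectivity. They also preserve semisimplicity, because $|S|$ is prime to $\ell$. By Clifford theory, the simple objects of a block of $\sC^\sharp$ all occur in objects induced from one block of $\sC$. So by Lemma \ref{L:sym}, each block of $\sC^\sharp$ has a progenerator $P$ such that $\sfB=\End(P)$ is finite free over $O$, and $\overline\sfB=\sfB/\ell$ is self-injective. The group $D$ maps to the center of $\sfB$.

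\subsection{Derivations}

\begin{proposition}\label{P:der}
For every homomorphism $\theta:D\to O/\ell^n$ there is an $O$-linear derivation $\partial$ of $\sfB/\ell^n$ with $\partial u=\theta(u)u$ for all $u\in D$.
\end{proposition}

\begin{proof}
We work with coefficients $O/\ell^n$. Let $\Phi$ be the fiber of the transformation $\xi$ of Proposition \ref{P:xi}. For projective $Q$ we have a natural exact sequence
\[
0\to\cA*Q\to\Phi(Q)\to Q\to0.
\]
It splits, so $\xi_Q=0$. For a splitting $\sigma$ and $f\in\End(Q)$, put
\[
\partial_Qf=\Phi(f)\sigma-\sigma f\in\Hom(Q,\cA*Q).
\]
This is a derivation in $f$.

Take $Q=\Res(P/\ell^n)$. Compose $\partial_Q$ with the structure map $\cA*Q\to Q$, and then with the projection
\[
\End(Q)=\bigoplus_{s\in S}\Hom(s^*P,P)/\ell^n\longrightarrow\sfB/\ell^n.
\]
Both are maps of $\sfB$-bimodules. So we obtain a derivation $\partial$ of $\sfB/\ell^n$.

Let $W$ be faithful. Choose a basis of $W$ consisting of weight vectors for $\hT_1$. By \eqref{E:proj}, $T_WQ$ is a sum of copies of $Q$, on which $\tau$ acts by the diagonal matrix $(u_\lambda)$. We give $T_WQ$ the direct sum splitting.

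Since $\xi_Q=0$, Proposition \ref{P:xi} says that the $W_E$-equivariant extension $\Phi(T_WQ)$ has class $\theta_W$. Restrict this identity to the subgroup generated by $\tau$. After replacing $\theta$ by $-\theta$ in the construction if necessary, it reads
\[
\partial_{T_WQ}(\tau)\,\tau^{-1}=\theta(\tau)+g-\tau g\tau^{-1}
\]
for some $g\in\Hom(T_WQ,\cA*T_WQ)$. Project to matrices over $\sfB/\ell^n$ and take diagonal entries. The term $g-\tau g\tau^{-1}$ disappears, because $u_\lambda$ is central. We get $\partial(u_\lambda)u_\lambda^{-1}=\theta(u_\lambda)$.

The elements $u_\lambda$ generate $D$, and $u\mapsto\partial(u)u^{-1}$ is a homomorphism. This proves the proposition.
\end{proof}

\begin{proposition}\label{P:free}
The algebra $\sfB$ is free over $R$. Put $\sfB_0=\sfB\otimes_Rk$. For simple $\sfB$-modules $M,M'$ there is an isomorphism of graded vector spaces
\[
\Ext^*_{\overline\sfB}(M,M')\cong\Ext^*_{\sfB_0}(M,M')\otimes H^*(D,k).
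\]
\end{proposition}

\begin{proof}
Write $D=\prod_{i=1}^r\bZ/\ell^{n_i}$, with projections $\theta_i$. Let $a_i\in H^1(D,k)$ be the reduction of $\theta_i$, and let $b_i\in H^2(D,k)$ be its Bockstein. Then $H^*(D,k)$ is exterior on the $a_i$ and polynomial on the $b_i$.

The derivation attached to $\theta_i$ has a class in the Hochschild cohomology group $HH^1(\sfB,\sfB/\ell^{n_i})$. Let $\widetilde a_i\in HH^1(\overline\sfB)$ be its reduction, and let $\widetilde b_i\in HH^2(\overline\sfB)$ be its Bockstein. By Proposition \ref{P:der}, these classes restrict to $a_i\cdot1$ and $b_i\cdot1$ in $HH^*(kD,\overline\sfB)=H^*(D,\overline\sfB)$. So for each $\overline\sfB$-module $M$, the classes $a_i\cdot\mathrm{id}_M$ and $b_i\cdot\mathrm{id}_M$ in $\Ext^*_{kD}(M,M)$ come from $\Ext^*_{\overline\sfB}(M,M)$.

For $M=\overline\sfB$ this shows that $b_i\cdot\mathrm{id}_M=0$. The space $H^*(D,\End_kM)$ is finitely generated over $k[b_1,\dots,b_r]$, so it is finite-dimensional. Hence $\overline\sfB$ is free over $kD$, and $\sfB$ is free over $R$.

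Now let $M'$ be simple, so that $D$ acts trivially on it. By freeness, the complex $\RHom_{\overline\sfB}(\sfB_0,M')$ of $\sfB_0$-modules has cohomology $H^*(D,k)\otimes M'$. A monomial of degree $j$ in the $\widetilde a_i,\widetilde b_i$ gives a morphism $M'[-j]\to M'$ over $\overline\sfB$. By adjunction it gives a morphism $M'[-j]\to\RHom_{\overline\sfB}(\sfB_0,M')$ over $\sfB_0$.

The sum of these morphisms, over a monomial basis of $H^*(D,k)$, is a quasi-isomorphism. Apply $\RHom_{\sfB_0}(M,-)$ to conclude.
\end{proof}

\subsection{Growth of extension groups}

\begin{proposition}\label{P:growth}
For simple $\sfB$-modules $M,M'$, the sum $\sum_{i\le N}\dim\Ext^i_{\overline\sfB}(M,M')$ is bounded by a constant times $N^r$ for $N\geq1$.
\end{proposition}

\begin{proof}
Put $\cF=\Res M$ and $\cF'=\Res M'$, and work with coefficients in $k$. The groups in question are summands of $\Ext^*(\cF,\cF')$. We first show that this space is finitely generated over $k[\zeta_1,\dots,\zeta_m]$.

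Fix a basic $b$. Let $\mathcal K$ be the tensor product of the cones of $\zeta_1,\dots,\zeta_m$, viewed as a complex of smooth representations of $G_b(E)$. By Lemma \ref{L:zeta}, $\mathcal K$ is perfect over every elementary abelian $\ell$-subgroup. A compact open subgroup has finite $\ell$-Sylow subgroups. So $\mathcal K$ is perfect over every compact open subgroup, by Chouinard's theorem \cite[Theorem 5.2.4]{Ben}.

The chain complex of the building now shows that $\mathcal K\otimes\cF$ has finite projective dimension over $G_b(E)$. So $\Ext^*(\mathcal K\otimes\cF,\cF')$ is finite-dimensional. Remove the cones one at a time, using the long exact sequences and the graded Nakayama lemma. This gives finite generation.

It remains to show that the $\zeta_j$ act on $\cF$ through a commutative algebra generated by $r$ elements of degree $2$. By \eqref{E:proj} we have $T_V\cF=V\otimes_k\cF$, with $W_E$ acting through $\bphi$. Write
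\[
\sfL_\cF=\sum_ih_i\otimes e_i\in\End(V)\otimes\Ext^2(\cF,\cF),
\]
with the $e_i$ linearly independent. On $T_VT_V\cF=V\otimes V\otimes\cF$ we have
\[
\sfL_{T_V\cF}=\sum_ih_i\otimes1\otimes e_i,\qquad T_V(\sfL_\cF)=\sum_i1\otimes h_i\otimes e_i.
\]
The first equality holds by additivity. The second follows from the first and from \eqref{E:comm} at a geometric point of $\Delta$, where $\Gys(\Omega)$ vanishes.

These two operators commute, by naturality of $\sfL$. Taking the $h_i$ linearly independent as well, we see that the $e_i$ commute. By (L1), the sum of the two operators is the operator $\sfL$ for $V\otimes V$. It commutes with the Lie bracket $V\otimes V\to V$. So each $h_i$ is a derivation of $\hg$, and hence lies in $\ad\hg$, as the Killing form is nondegenerate.

Finally, $\sfL$ is defined over $\Div$, so it is $W_E$-equivariant. Thus $h_i\in H^0(W_E,\hg(1))$, which has dimension $r$. There are therefore at most $r$ elements $e_i$. The class $\zeta_j$ acts on $\cF$ by $\tr(\sfL_\cF^j)$, which is a polynomial in them.
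\end{proof}

\subsection{Proof of Theorem \ref{T:main}}\label{S:end}

The sum $\sum_{i\le N}\dim H^i(D,k)$ grows like $N^r$. So Propositions \ref{P:free} and \ref{P:growth} show that $\Ext^*_{\sfB_0}(M,M')$ is finite-dimensional for all simple $M,M'$. Hence $\sfB_0$ has finite global dimension.

Since $\overline\sfB$ is free over $kD$, we have $\sfB_0\cong\overline\sfB^D=\Hom_{\overline\sfB}(\sfB_0,\overline\sfB)$. So $\sfB_0$ is self-injective, and therefore semisimple.

Thus $\sfB$ is a finite free algebra over the strictly henselian local ring $R$, with semisimple special fiber. It is a product of matrix algebras over $R$. Consequently $\sC^\sharp$ is a product of copies of $\Mod(R)$, indexed by its simple objects.

The group $S$ permutes these copies. Let $H_i$ be the stabilizer of one copy in the $i$-th orbit. It acts semilinearly on that copy, and this action defines a class $\alpha_i\in H^2(H_i,R^\times)$. Since $|H_i|$ is prime to $\ell$, this group equals $H^2(H_i,O^\times)$. Taking $S$-equivariant objects gives
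\[
\sC\cong\prod_i\Mod(R\rtimes_{\alpha_i}H_i).
\]
The description of the spectral action is \eqref{E:proj}. \qed

\section{Applications}\label{S:app}

\subsection{Lifting and reduction}

The lifts of $\bphi$ are the parameters $\varphi_\chi$ attached to the characters $\chi:D\to\Qlb^\times$. Two of them are conjugate exactly when the characters are in the same $S$-orbit.

By Theorem \ref{T:main}, the simple objects of $\sC$ are indexed by pairs $(i,U)$, where $U$ is an irreducible $\alpha_i$-projective representation of $H_i$. Such a $U$ lifts to $O$, and the projective cover of the simple object is $R\otimes U$.

The irreducible objects over $\Qlb$ are indexed by triples $(i,\chi,U')$ up to $H_i$-conjugacy, where $U'$ is an irreducible $\alpha_i$-projective representation of the stabilizer $H_{i,\chi}$. Such an object has parameter $\varphi_\chi$, and its reduction is $\Ind_{H_{i,\chi}}^{H_i}U'$.

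\begin{corollary}\label{C:lift}
Let $\overline\pi$ be an irreducible $k$-representation of $G(E)$ with parameter $\bphi$. It is the reduction of an irreducible representation with parameter $\varphi_0$. For every $\chi$, it occurs in the reduction of an irreducible representation of $G(E)$ with parameter $\varphi_\chi$.
\end{corollary}

\begin{proof}
Let $\overline\pi$ correspond to $(i,U)$. For the first claim take $(i,1,U)$. For the second take $(i,\chi,U')$, with $U'$ a constituent of $U|_{H_{i,\chi}}$. These objects lie in the block of $\overline\pi$, so they are representations of the same group.
\end{proof}

\subsection{The categorical conjecture}

Let $G$ be quasi-split, and let $\mathcal W$ be the part in $\sC$ of a Gelfand--Graev representation. On $\cP$, the conjecture \cite[Conjecture I.10.2]{FS} says that $N\mapsto N*\mathcal W$ is an equivalence from $\Perf(\cP)$ to the compact objects of $\sD(\Bun_G,O)_\cP$. Indeed, the singular support on $\cP$ consists of semisimple elements, so the coherent complexes with nilpotent singular support are the perfect ones.

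\begin{corollary}\label{C:cat}
This functor is an equivalence if and only if the corresponding functor from $\Perf(BS)$ to the compact objects of $\sD(\Bun_G,\Qlb)_{\varphi_0}$ is an equivalence.
\end{corollary}

\begin{proof}
Twisted coinvariants under a unipotent group are exact, and they are finite-dimensional on representations of finite length. So $\mathcal W$ is projective, and finitely generated in each block. It therefore corresponds to a family $(R\otimes U_i)_i$, with $U_i$ an $\alpha_i$-projective representation of $H_i$. By Theorem \ref{T:main}, each of the two functors is an equivalence exactly when there is a single index $i$, we have $H_i=S$, and $\dim U_i=1$.
\end{proof}

\subsection{Formal degrees}

Normalize Haar measure so that open pro-$p$ subgroups have volume a power of $\sqrt p$. Let $v_\ell$ be the $\ell$-adic valuation.

\begin{corollary}\label{C:degree}
Let $\pi$ be an irreducible $\Qlb$-representation of $G(E)$ whose parameter $\varphi$ lifts $\bphi$. Its formal degree satisfies
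\[
v_\ell(d(\pi))=-v_\ell(|D|)=v_\ell(\gamma(0,\on{Ad}\circ\varphi,\psi)).
\]
\end{corollary}

\begin{proof}
For the symmetrizing form of Lemma \ref{L:sym}, the Schur element of $\pi$ is $d(\pi)^{-1}$ up to a unit. The valuation of a Schur element does not depend on the form, and it is Morita invariant. The irreducible representations of $R\rtimes_{\alpha}H$ have dimension prime to $\ell$. So their Schur elements have the valuation of $|D|$. This gives the first equality.

We have $\hg^{\varphi(I_E)}=\on{Lie}\hT_1$. Up to a power of $\sqrt q$ and a root of unity, the $\gamma$-factor is therefore $\det(1-F)/\det(q-F)$. The numerator is a unit by Proposition \ref{P:component}(2), and the denominator has the valuation of $|D|$.
\end{proof}

The remaining factors in the conjecture of \cite{HII} are the order of a centralizer and the dimension of one of its representations, and both are prime to $\ell$. So this is the $\ell$-part of that conjecture. For a fixed $\pi$ with supercuspidal parameter $\varphi$, it applies in particular to every $\ell\ne p$ with $\ell>\dim G+1$ that does not divide $|\varphi(W_E)|$. Here we use that $\varphi$ is independent of $\ell$ \cite{Sch25}.

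\subsection{Congruences between automorphic forms}

Let $\mathbf G$ be a semisimple group over a totally real field $\mathbf F$, compact at infinity, and let $v$ be a place with $\mathbf G_v=G$. Let $K^v$ be a level away from $v$ such that no conjugate of $\mathbf G(\mathbf F)$ meets $K^vG(E)$ in an element of order $\ell$. Let $\mathcal M$ be the module of $O$-valued automorphic forms of level $K^v$, with its smooth action of $G(E)$.

\begin{corollary}\label{C:aut}
Let $\Pi$ be an automorphic representation occurring in $\mathcal M\otimes\Qlb$ such that the parameter of $\Pi_v$ lifts $\bphi$. For every lift $\varphi$ of $\bphi$ there is an automorphic representation $\Pi'$ in $\mathcal M\otimes\Qlb$, with Hecke eigenvalues congruent to those of $\Pi$ at the unramified places, such that $\Pi'_v$ has parameter $\varphi$.
\end{corollary}

\begin{proof}
The module $\mathcal M$ is admissible, and it is projective over every compact open subgroup of $G(E)$. So it has finite projective dimension, by the chain complex of the building.

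Take its component in the block of $\Pi_v$, and localize at the residual Hecke eigensystem of $\Pi$. We obtain a nonzero summand that is finitely generated and flat over $O$. It is projective by Lemma \ref{L:sym}. So it has a summand $R\otimes U$, in which every character $\chi$ of $D$ occurs.
\end{proof}

\end{document}
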